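\documentclass[12pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}

\begin{document}

\title[Expansive homeomorphisms of simply connected manifolds]{On expansive homeomorphisms of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct closed simply connected $4$-manifolds which carry
expansive homeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of positive dimension, equipped
with a distance $d$. A homeomorphism $h$ of $M$ is {\em expansive} if
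there is $\epsilon>0$ such that any two distinct points $x,y$ satisfy
$d(h^kx,h^ky)>\epsilon$ for some $k\in\Z$. The basic examples are
Anosov diffeomorphisms and pseudo-Anosov homeomorphisms of closed
surfaces. Our subject is the following problem.

\begin{q}\label{q1}
Can a closed simply connected manifold carry an expansive
homeomorphism?
\end{q}

This is the topological counterpart of the old problem of finding an
Anosov diffeomorphism on a simply connected manifold
(cf.~\cite{Sm,GL}). The known results point toward a negative answer.
Hiraide~\cite{Hi} and Lewowicz~\cite{Le} proved that $S^2$ has no
expansive homeomorphism. Vieitez~\cite{Vi} showed that $T^3$ is the only
closed orientable $3$-manifold having one with dense topologically
hyperbolic periodic points, and Artigue, Brum and Potrie~\cite{ABP}
extended this to higher dimensions under a codimension one hypothesis.
Further examples come from products, from ramified covers of
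tori~\cite{OR,Gr}, and from the quasi-Anosov construction of Franks and
Robinson~\cite{FR}. To our knowledge, every example so far lives on a
manifold with infinite fundamental group.

It is easy to get rid of the fundamental group by dividing a torus by
a finite group, but expansiveness is then lost. The sphere $T^2/\pm1$
has four one-pronged singularities, and only weaker forms of
hyperbolicity survive (see~\cite{ACOS}). A Kummer automorphism of a K3
surface has periodic $2$-spheres, so it is not expansive either; for
recent work on maps of pseudo-Anosov type on K3 surfaces,
see~\cite{FL}. A branched cover can unfold the one-pronged
singularities, and this leads to a more concrete question.

\begin{q}\label{q2}
Can such a quotient be made expansive by passing to a branched cover
which is still a simply connected manifold?
\end{q}

Theorem~\ref{thm:main} answers both questions positively in dimension
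four. Our examples have dense hyperbolic periodic points, so by the
results above four is the least dimension in which such examples exist.

Our construction resembles the one used by Colin, Honda and
Laudenbach~\cite[Section~3]{CHL} in their study of the flux. Following
Thurston~\cite{Th}, they match the powers of affine Dehn twists so that
the product is given by one hyperbolic matrix in all the charts of a
singular flat structure. The topology is controlled separately, by the
choice of the curves, and the map acts trivially on first homology.
This is possible because its foliations are not orientable. Our map is
also a product of affine twists, but in dimension four, where there is room to remove
the entire fundamental group.

We borrow an observation of Campana~\cite{Ca}: a fiber whose
components have coprime multiplicities, all at least $2$, behaves like
a multiple fiber for differentials but not for the fundamental group.
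Section~\ref{sec:affine} gives a local criterion for expansiveness, and
Section~\ref{sec:proof} builds a simply connected manifold which
satisfies it.

\section{Affine maps of branched covers}\label{sec:affine}

\subsection{Affine twists}

Let $E=\R^2/\Z^2$, with its standard complex structure, and let
$\wp:E\to P=E/\pm1$ be the quotient map. Then $P$ is a Riemann sphere.
Its flat metric has four cone points of angle $\pi$, the {\em corners}.
The eight curves $\{e\}\times P$ and $P\times\{e\}$, where $e$ is a
corner, are the {\em mirrors}. A point of $P$ is {\em rational} if it
is the image of a torsion point. By {\em flat coordinates} $(z_1,z_2)$
we mean linear coordinates on $E\times E$. On $P\times P$ and its
covers they are defined up to signs and translations.

Fix $c\in E$ of order $3$ and set
$$D=\{(\wp(z),\wp(z+c)) : z\in E\}\subset P\times P.$$
Since $2c\neq0$, this parametrization is an embedding, and $D$ is a
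smooth curve of bidegree $(2,2)$. It meets each mirror at a single
point, whose other coordinate lies in the set $Q=\wp(c+E[2])$. This set
contains no corner. At the intersection point with $\{e\}\times P$
there are flat coordinates such that $(z_1^2,z_2)$ is a holomorphic
chart of $P\times P$ and $D=\{z_2^2=z_1^2\}$.

By a {\em cover} we mean a connected smooth complex projective surface
$M$ with a finite morphism $p:M\to P\times P$ which is unramified
outside a curve $Z$ of the following kind: $Z$ is the union of $D$, the
mirrors, and finitely many curves $\{q\}\times P$, $P\times\{q\}$ with
$q$ rational.

The matrices
$$g_1=\begin{pmatrix}1&m_0\\0&1\end{pmatrix},\qquad
g_2=\begin{pmatrix}1&0\\m_0&1\end{pmatrix}$$
act on $P$ as affine powers of Dehn twists, of opposite signs. Let
them act diagonally on $P\times P$. If $m_0$ is sufficiently divisible
they fix the finitely many torsion points involved, and so preserve
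$Z$. The group $\pi_1(P\times P\setminus Z)$ has finitely many
subgroups of each finite index. Hence, after replacing $m_0$ by a
multiple, both maps lift to $M\setminus p^{-1}(Z)$. The lifts extend to
homeomorphisms of $M$ by the uniqueness of the completion of a
branched cover~\cite{Fo}. We denote their product by $h$. It covers the
diagonal action of
$$g_1g_2=\begin{pmatrix}m_0^2+1&m_0\\m_0&1\end{pmatrix}.$$

This matrix is symmetric, with eigenvalues $\lambda>1$ and
$\lambda^{-1}$. We rotate both flat coordinates by the same angle, so
that it becomes $z\mapsto\lambda\re z+i\lambda^{-1}\im z$. This does not
change the local equations of $Z$.

A Euclidean triangulation of $P\times P$ in which $Z$ is a subcomplex
lifts to $M$. Let $\ell$ be the resulting length and $d$ the path
distance. For a piecewise linear path $\gamma$, let $\ell^+(\gamma)$ and
$\ell^-(\gamma)$ be the lengths of $(\re z_1,\re z_2)$ and
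$(\im z_1,\im z_2)$ along $\gamma$. Then $\ell^\pm\leq\ell\leq
\ell^++\ell^-$, and
\begin{equation}\label{eq:scale}
\ell^\pm(h\gamma)=\lambda^{\pm1}\ell^\pm(\gamma),\qquad
\ell(h^{\pm1}\gamma)\leq\lambda\,\ell(\gamma).
\end{equation}

\subsection{Two local models}

Let $K_a$ be the flat cone of angle $a\pi$, that is, the $u$-plane with
flat coordinate $\zeta=\pm u^{a/2}$. A {\em product chart} is an open
subset of $M$ identified with a product of two round disks about the
apexes in $K_a\times K_b$, where $a,b\geq2$, in such a way that
$\zeta_1,\zeta_2$ are two of the three functions $z_1$, $z_2$,
$z_2-z_1$.

\begin{lemma}\label{lemma:product}
There is an absolute constant $C_0$ such that, if two paths
$\gamma,\gamma'$ in a product chart both join $x$ to $y$, then
$d(x,y)\leq C_0(\ell^+(\gamma)+\ell^-(\gamma'))$.
\end{lemma}

\begin{proof}
First consider one cone $K_a$. The set $\{\re\zeta\neq0\}$ consists of
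$a\geq2$ convex sectors of angle $\pi$. Along any path, the total
variation of $\re\zeta$ is at least the difference of the values of
$|\re\zeta|$ at the endpoints. It is at least their sum if the
endpoints are not in a common sector. A geodesic is a straight segment
or a pair of radii, and in each case it attains the bound. The same
holds for $\im\zeta$. So the distance between the endpoints is at most
$\ell^+(\gamma)+\ell^-(\gamma')$. The lemma follows by applying this to
both factors, since the disks are convex and $(\zeta_1,\zeta_2)$
differs from $(z_1,z_2)$ by one of finitely many real matrices.
\end{proof}

The second model is $Y_{a,b}=\C^2$, with coordinates $(u,v)$ and with
flat coordinates defined by
$$s=u^a,\qquad t=v^b,\qquad z_1^2=st,\qquad z_2=\tfrac12(s+t).$$
We also put $w=\frac12(s-t)$, so that $w^2=z_2^2-z_1^2$. Thus $Y_{a,b}$
is a cover of the $(z_1^2,z_2)$-plane, branched along a mirror and $D$.
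Multiplication of $(z_1,z_2)$ by a nonzero complex number lifts to
$Y_{a,b}$. In particular $Y_{a,b}$ has dilations, and it has a symmetry
which exchanges $\ell^+$ and $\ell^-$. Let $d^\pm(x,y)$ be the infimum
of $\ell^\pm$ over all paths from $x$ to $y$ in $Y_{a,b}$.

\begin{lemma}\label{lemma:tangency}
Suppose $a,b\geq2$. If $x,y\in Y_{a,b}$ satisfy $d^+(x,y)=d^-(x,y)=0$,
then $x=y$.
\end{lemma}

\begin{proof}
The map $r=(|\re z_1|,\re z_2)$ takes the same value at $x$ and $y$.
Write $Y_{a,b}$ as a finite complex of closed convex polyhedral cones
on which $r$ is linear. Some neighborhood $O$ of $r(x)$ is disjoint
from the images of all the cones which miss the level set
$r^{-1}(r(x))$. A path from $x$ to $y$ with small $\ell^+$ stays in
$r^{-1}(O)$. Hence every cone that it meets, faces included, intersects
the level set in a nonempty convex set. It follows that $x$ and $y$ are
joined by a path $\gamma$ on which $|\re z_1|$ and $\re z_2$ are
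constant. Likewise they are joined by a path $\gamma'$ on which
$|\im z_1|$ and $\im z_2$ are constant. We call $\gamma$ {\em free} if
$\re z_1\neq0$ on it, and $\gamma'$ {\em free} if $\im z_1\neq0$ on it.

Along a free path $st\neq0$. We can therefore choose continuous square
roots $\sigma,\tau$ of $s,t$, and set
$$z_1=\sigma\tau,\qquad \xi=\frac{\sigma+\tau}{\sqrt2},\qquad
\eta=\frac{\sigma-\tau}{\sqrt2}.$$
Then $\xi^2=z_2+z_1$, $\eta^2=z_2-z_1$ and $\xi\eta=w$. We claim:
\begin{enumerate}
\item along a free path, the arguments of $\sigma$ and $\tau$ each
change by less than $3\pi/2$;
\item if $(\xi,\eta)$ has the same value at both ends of a free path,
then $x=y$.
\end{enumerate}
By symmetry it suffices to consider $\gamma$, on which $\re\xi^2$ and
$\re\eta^2$ are distinct constants. We may exchange $\xi$ and $\eta$,
and multiply both by a power of $i$. So we can assume that
$\re\xi^2>\max(0,\re\eta^2)$ and that $\xi$ stays in the closed
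quadrant $W=\{|\im\zeta|\leq\re\zeta\}$. The function
$\re\zeta^2=(\re\zeta+\im\zeta)(\re\zeta-\im\zeta)$ does not decrease
when an element of $W$ is added to a point of $W$. Hence
$\pm\eta\notin\xi+W$, which means that $\sigma$ and $\tau$ avoid $-W$.
This proves (1). In (2), the changes of argument are multiples of
$2\pi$, so they vanish by (1), and $u,v$ return to their initial
values.

\s\n{\em Case 1: both paths are free.} Continue $\sigma,\tau$ around
the loop formed by $\gamma$ and $\gamma'$. The winding number of
$s=u^a$ is a multiple of $a\geq2$, and by (1) its absolute value is
less than $3$. It is therefore even, and $\sigma$ returns to its
initial value. The same holds for $\tau$.

Now $\xi(x)$ and $\xi(y)$ are joined by a path on which $\re\xi^2$ is
constant and by a path on which $\im\xi^2$ is constant. So they have
the same square. If this square is nonzero, then one of the two paths
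lies on a single branch of a hyperbola, which contains no pair of
opposite points. Thus $\xi(x)=\xi(y)$. Similarly $\eta(x)=\eta(y)$, and
(2) applies.

\s In the remaining cases we may assume that $\gamma$ is not free. Then
$z_1^2$, $z_2$ and $w^2$ have the same values at $x$ and $y$. If
$\re z_2\neq0$, then along $\gamma$ the numbers $z_2\pm z_1$ lie in one
open half-plane bounded by $i\R$, so their product $w^2$ avoids
$(-\infty,0]$. Consequently,
\begin{equation}\label{eq:w}
\re z_2\neq0\quad\Longrightarrow\quad
\re w\neq0\text{ on }\gamma,\text{ and }w(x)=w(y).
\end{equation}

\n{\em Case 2: $\gamma'$ is free.} Define $\xi,\eta$ along $\gamma'$.
Since $\im z_1$ is constant there and $\re z_1$ vanishes at both ends,
$\xi^2$ and $\eta^2$ have the same values at both ends. One of the two
constants $\im\xi^2$, $\im\eta^2$ is nonzero, say the first. Then
$\xi(x)=\xi(y)\neq0$. If $\im\eta^2\neq0$, then also $\eta(x)=\eta(y)$.
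Otherwise $\eta^2=\re z_2$ at the ends. Either this number is zero, or
\eqref{eq:w} and $\xi\eta=w$ give $\eta(x)=\eta(y)$. In all cases (2)
applies.

\s\n{\em Case 3: neither path is free.} Then $z_1=0$ at $x$ and $y$. If
$z_2=0$, both points are the origin. Otherwise, by symmetry, we may
assume $\re z_2\neq0$. By \eqref{eq:w}, the pair $(s,t)$ has the same
value at $x$ and $y$, say with $t=0$ and $w=z_2$. Along $\gamma$ the
sign of $\re w$ is then that of $\re z_2$, so $s=z_2+w$ stays in an
open half-plane. Hence $u(x)=u(y)$, while $v(x)=v(y)=0$.
\end{proof}

\subsection{A criterion for expansiveness}

Let $\mathcal T\subset M$ be the finite set of points lying over the
intersections of $D$ with the mirrors. We say that the cover $M$ is
{\em unfolded} if the following two conditions hold:
\begin{itemize}
\item every point outside $\mathcal T$ lies in a product chart;
\item near every point of $\mathcal T$, up to exchanging $z_1$ and
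$z_2$, the cover is isomorphic to a neighborhood of the origin in some
$Y_{a,b}$ with $a,b\geq2$.
\end{itemize}

\begin{lemma}\label{lemma:criterion}
If $M$ is unfolded, then $h$ is expansive.
\end{lemma}

\begin{proof}
Suppose not. Then there are points $x_j\neq y_j$ with
$\sup_kd(h^kx_j,h^ky_j)\to0$ as $j\to\infty$. After moving each pair
along its orbit, we may assume that this supremum is less than
$2\delta_j$, where $\delta_j=d(x_j,y_j)$. For $k\geq0$, join the images
of $x_j,y_j$ under $h^{\pm k}$ by a path of length less than
$2\delta_j$, and pull it back. By \eqref{eq:scale} we obtain paths
$\gamma^\pm_{j,k}$ from $x_j$ to $y_j$ with
\begin{equation}\label{eq:paths}
\ell^\pm(\gamma^\pm_{j,k})\leq2\lambda^{-k}\delta_j,\qquad
\ell(\gamma^\pm_{j,k})\leq2\lambda^{k}\delta_j.
\end{equation}

There is $\kappa>0$ such that, for every $x\notin\mathcal T$, the ball
of radius $\kappa\,d(x,\mathcal T)$ about $x$ lies in a product chart.
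Away from $\mathcal T$ this follows from compactness, and it extends to
a neighborhood of $\mathcal T$ by the dilations of the models.

Assume that $d(x_j,\mathcal T)/\delta_j\to\infty$. Fix $k$ with
$4C_0\lambda^{-k}<1$. For large $j$, both paths $\gamma^\pm_{j,k}$ lie
in one product chart. Lemma~\ref{lemma:product} then gives
$\delta_j\leq4C_0\lambda^{-k}\delta_j$, a contradiction.

Otherwise, along a subsequence, $x_j$ is at distance $O(\delta_j)$ from
one point of $\mathcal T$. Dilate the corresponding model by
$1/\delta_j$. Along a further subsequence, the pairs converge to points
$x,y\in Y_{a,b}$ at distance $1$. For fixed $k$ and large $j$ the paths
$\gamma^\pm_{j,k}$ lie in the model neighborhood. Since
$d^\pm\leq d$, the estimates \eqref{eq:paths} pass to the limit and
give $d^\pm(x,y)\leq2\lambda^{-k}$ for every $k$. This contradicts
Lemma~\ref{lemma:tangency}.
\end{proof}

We can now state our result.

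\begin{thm}\label{thm:main}
There exist closed simply connected smooth $4$-manifolds, with
arbitrarily large second Betti number, which carry an expansive
homeomorphism. They are complex projective surfaces. The homeomorphism
has a dense set of hyperbolic periodic points, and is ergodic for a
nonatomic invariant measure of full support.
\end{thm}

\n{\bf Remark.} In an unfolded cover, every ramification index over a
mirror is at least $2$. If they were all even, a finite unramified
cover of $M$ would map onto $E\times E$, and $\pi_1(M)$ would be
infinite. So odd indices are necessary, and the form $d\re z_1$ cannot
be given a global sign. This is the analogue of the nonorientability of
the foliations in~\cite{CHL}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $N$ be the double cover of $P\times P$ branched along $D$. Let
$f_1,f_2:N\to P$ be the two projections, and $H_1,H_2$ the classes of
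their fibers. The preimage of a mirror has the local equation
$w^2=z_2^2$ at its point over $D$, and consists of two rational curves
which cross once. All the other fibers of $f_1$ and $f_2$ are smooth.
The sixteen curves over the mirrors are arranged as follows.

\begin{lemma}\label{lemma:lines}
The surface $N$ is the blow-up of $\PP^1\times\PP^1$ at four points
$q_1,\dots,q_4$, no two on the same ruling, with the following
properties. Let $B_i$ be the exceptional curves, $B_i'$ and $B_i''$ the
strict transforms of the two rulings through $q_i$, and $L_i$ that of
the $(1,1)$-curve through the three points other than $q_i$. Then:
\begin{itemize}
\item the singular fibers of $f_1$ are $B_1+L_2$, $B_2+L_1$,
$B_3'+B_4''$, $B_4'+B_3''$;
\item the singular fibers of $f_2$ are $B_3+L_4$, $B_4+L_3$,
$B_1'+B_2''$, $B_2'+B_1''$;
\item each of the three divisors
$$B_1+B_2-B_3-B_4,\quad B_3'+B_4'-B_1'-B_2',\quad
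B_3''+B_4''-B_1''-B_2''$$
is linearly equivalent to $H_1-H_2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $-K_N=H_1+H_2$, which is ample and has square $4$. So $N$ is a
del Pezzo surface of degree $4$. We recall from~\cite[Chapter~8]{Do}
that such a surface is the blow-up of $\PP^2$ at five points in general
position. If $\Lambda$ is the class of a line and
$\varepsilon_1,\dots,\varepsilon_5$ are the exceptional classes, then
its conic bundles have the classes $\Lambda-\varepsilon_i$ and
$-K_N-(\Lambda-\varepsilon_i)$. The statement is symmetric in $f_1$ and
$f_2$, so we may assume that $H_1=\Lambda-\varepsilon_5$.

The pencils $R'=\Lambda-\varepsilon_3$ and $R''=\Lambda-\varepsilon_4$
define a map to $\PP^1\times\PP^1$ which blows down the four disjoint
curves
$$B_1=\varepsilon_1,\quad B_2=\varepsilon_2,\quad
B_3=\Lambda-\varepsilon_3-\varepsilon_4,\quad B_4=\varepsilon_5.$$
No two of their images are on the same ruling, because $-K_N$ is ample.
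Now $H_1=R'+R''-B_3-B_4$ and $H_2=R'+R''-B_1-B_2$. The three assertions
follow from $B_i'=R'-B_i$, $B_i''=R''-B_i$ and
$L_i=R'+R''-\sum_{j\neq i}B_j$.
\end{proof}

A {\em weight} on a normal projective surface $V$ assigns an integer
$\nu\geq1$ to each irreducible curve, with $\nu=1$ for all but finitely
many. Curves with $\nu>1$ are called {\em marked}. On $N$ we set
$$\nu(B_i)=6,\qquad\nu(B_i')=5,\qquad\nu(B_i'')=7,$$
and mark nothing else.

We call a morphism $f:V\to P$ {\em admissible} if it has the following
properties.
\begin{itemize}
\item Its fibers are connected and reduced, and only the fibers over
the corners contain marked curves.
\item The fiber over each corner has two components. They cross
transversely at some smooth point of $V$ which lies on no other marked
curve.
\item The weights of these components are $6$ and $1$ over two corners
$e,e'$, and $5$ and $7$ over the other two.
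\end{itemize}
By Lemma~\ref{lemma:lines}, $f_1$ and $f_2$ are admissible.

Fix a positive multiple $n$ of $210$. Given an admissible $f$, we
define a {\em mixed base change} as follows. Choose a finite set
$\Sigma\subset P$ containing the corners, outside which $f$ is a smooth
fiber bundle with the marked curves forming a subbundle. Choose a disk
$\Delta\subset P\setminus\Sigma$. Take a list of cyclic covers of $P$
branched at $e$ and $e'$, each of degree $2$ or $3$, such that both
degrees occur and the total degree is $n$. Join each cover to the next
by slitting one sheet of each over an arc in $\Delta$ and gluing
crosswise. We choose these arcs disjoint and with rational endpoints.
The result is a connected sum of spheres, hence a holomorphic map
$\rho:C\to P$ of degree $n$ with $C\cong\PP^1$.

Let $V'=V\times_PC$. An irreducible curve of $V'$ receives the weight
of its image in $V$, with one exception. In the fiber over a point of
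local degree $m\in\{2,3\}$ above $e$ or $e'$, the component of weight
$6$ receives the weight $6/m$.

We first apply this to $(N,f_1)$, with $Q\subset\Sigma$, and obtain
$\rho_1:C_1\to P$ and a surface $V_1$. It is a double cover of
$C_1\times P$ branched along a reduced curve, so it is normal. The
induced map $f_2:V_1\to P$ is admissible. Indeed, its fibers are reduced
and connected double covers of $C_1$. The components of the singular
fibers of $f_2$ on $N$ are sections of $f_1$, so their preimages in
$V_1$ are irreducible. They cross over $Q$, where $\rho_1$ is
unramified.

We then apply the construction to $(V_1,f_2)$. This time we include in
$\Sigma$ both $Q$ and all points $q'$ such that $(q,q')\in D$ for some
branch value $q$ of $\rho_1$. We obtain $\rho_2:C_2\to P$ and a normal
surface $V_2$, which is a double cover of $C_1\times C_2$.

Since $C_1$ and $C_2$ are rational, $H_1$ and $H_2$ pull back to $n$
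times the classes of fibers of $V_2\to C_1$ and $V_2\to C_2$. Hence
there are rational functions $\varphi,\varphi',\varphi''$ on $V_2$
whose divisors are the pullbacks of the three divisors in
Lemma~\ref{lemma:lines}, up to $n$ times a Cartier divisor. Let $M_0$
be the normalization of $V_2$ in the field obtained by adjoining
$$\varphi^{1/6},\qquad(\varphi')^{1/5},\qquad(\varphi'')^{1/7}.$$
Then $M_0\to V_2$ is Galois. Its ramification index along each curve of
$V_2$ is the weight of that curve.

\begin{lemma}\label{lemma:unfolded}
The surface $M_0$ is smooth, and $M_0\to P\times P$ is an unfolded
cover.
\end{lemma}

\begin{proof}
By construction the branch locus has the required form. Consider a
point of $M_0$, with images $q\in N$ and $\bar q\in P\times P$. The
curves in each of the families $B_i$, $B_i'$, $B_i''$ are disjoint, and
units have local roots. So the germ of $M_0$ is the normalization of
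the germ $(N,q)$ after adjoining:
\begin{itemize}
\item a root of order $\nu$ of a local equation of each marked curve
through $q$;
\item for $j=1,2$, a root of $f_j-f_j(q)$, whose order is the local
degree of $\rho_j$.
\end{itemize}

If $\bar q\notin D$, then $f_1-f_1(q)$ and $f_2-f_2(q)$ are coordinates
on $N$, and we only adjoin roots of these. So $M_0\to P\times P$ has
the form $(u,v)\mapsto(u^a,v^b)$. When $f_j(q)$ is a corner, the
corresponding exponent is at least $2$. Indeed, the component of the
fiber through $q$ is either marked or one of the $L_i$, and in the
latter case $\rho_j$ has local degree $2$ or $3$. Both cone angles are
thus at least $2\pi$, and we have a product chart.

Next let $\bar q$ lie on $D$ but on no mirror, so that locally
$D=\{z_2=z_1\}$. By the choice of the second set $\Sigma$, at most one
of the maps $\rho_j$ is ramified, say $\rho_1$. The germ of $M_0$ then
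has coordinates $z_1^{1/a}$ and $(z_2-z_1)^{1/2}$ with $a\geq1$. This
is a product chart in $K_{2a}\times K_4$.

Finally let $\bar q$ lie on $D$ and on a mirror, say with $f_1(q)$ a
corner. Then $f_2(q)\in Q$, so $\rho_2$ is unramified. The surface $N$
has the local equation $w^2=z_2^2-z_1^2$. It has coordinates $s=z_2+w$
and $t=z_2-w$, in which $f_1$ is given by $z_1^2=st$. Up to exchanging
$s$ and $t$, we adjoin either $s^{1/5}$ and $t^{1/7}$, or $s^{1/6}$ and
$(st)^{1/m}$ with $m\in\{2,3\}$. Since $m$ divides $6$, the latter
amounts to adjoining $s^{1/6}$ and $t^{1/m}$. We obtain the model
$Y_{5,7}$, $Y_{6,2}$ or $Y_{6,3}$.
\end{proof}

We turn to the fundamental group. Given a weighted surface $V$ and a
connected open subset $O\subset V$, remove from $O$ the singular points
and the marked curves. Divide the fundamental group of what remains by
the $\nu$-th powers of the meridians of the marked curves, and call the
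quotient $\Pi(O)$. This group is unchanged if we also remove an
unmarked curve and kill its meridians. We define $\Pi$ of a general
fiber in the same way, using its intersections with the marked curves.

\begin{lemma}\label{lemma:trivial}
The group $\Pi(N)$ is trivial.
\end{lemma}

\begin{proof}
The complement of the marked curves is a product of two four-punctured
spheres. Its fundamental group is generated by meridians $\alpha_i$ of
$B_i'$ and $\beta_i$ of $B_i''$, and $\alpha_i$ commutes with $\beta_i$.
A meridian of $B_i$ is conjugate to $\alpha_i\beta_i$. The relations
$\alpha_i^5=\beta_i^7=(\alpha_i\beta_i)^6=1$ force
$\alpha_i=\beta_i=1$.
\end{proof}

\begin{lemma}\label{lemma:basechange}
In each of the two mixed base changes $V'\to V$ above, if $\Pi(V)$ is
finite then so is $\Pi(V')$.
\end{lemma}

\begin{proof}
Choose a base point $o\in\Delta$ off the slits. Let $F=f^{-1}(o)$ and
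$\Phi=\Pi(F)$. For $z\in\Sigma$, choose a disk $U_z$ around $z$ with $o$
on its boundary. We take these disks disjoint from the slits, and from
each other except at $o$.

We begin with a standard computation (cf.~\cite[Lemma~1.5]{No}). The
group $G_z=\Pi(f^{-1}(U_z\setminus\{z\}))$ is an extension
$$1\to\Phi\to G_z\to\Z\to1.$$
The group $\Pi(f^{-1}(U_z))$ is its quotient by the $\nu$-th powers of
the meridians of the components of $f^{-1}(z)$. These meridians map to
$1\in\Z$ because the fiber is reduced, and the weights have greatest
common divisor $1$. So $\Phi$ maps onto $\Pi(f^{-1}(U_z))$. Let $R_z$
be the kernel. If $F_\infty$ is the fiber over a point outside the
disks, van Kampen's theorem gives
$$\Gamma:=\Pi(V\setminus F_\infty)=\Phi/\langle R_z : z\in\Sigma\rangle.$$

We claim that $\Gamma$ is finite. A meridian $\mu$ of $F_\infty$
commutes with the group of a nearby fiber, so it is central in
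$\Gamma$, and $\Gamma/\langle\mu\rangle=\Pi(V)$ is finite. A general
hyperplane section of $V$ gives a relation in $\Gamma^{\rm ab}$ between
a positive multiple of $\mu$ and meridians of marked curves. Thus $\mu$
has finite order in $\Gamma^{\rm ab}$, and $\Gamma^{\rm ab}$ is finite.
By Schur's theorem, a group whose center has finite index has finite
commutator subgroup. This proves the claim.

The fibers of $V'\to C$ are also reduced, their weights have greatest
common divisor $1$, and $C$ is a sphere. The same computation therefore
shows that the group of a general fiber maps onto $\Pi(V')$.

Some slit joins a sheet of a cyclic cover of degree $2$ to a sheet of
one of degree $3$. Let $o_2,o_3\in C$ be the points over $o$ in these
two sheets. The fibers over them are both identified with $F$, which
gives two surjections $\Phi\to\Pi(V')$. They are conjugate, because
$o_2$ and $o_3$ are joined by a path in $\rho^{-1}(\Delta)$ and $f$ is
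trivial over $\Delta$. Let $R$ be their common kernel. It remains to
show that $R_z\subset R$ for all $z\in\Sigma$, since $\Pi(V')$ is then
a quotient of $\Gamma$.

If $z\neq e,e'$, the disk $U_z$ lifts homeomorphically through $o_2$,
and the inclusion is clear. Let $z$ be $e$ or $e'$. The fiber has a
component $B$ of weight $6$ and a component $L$ of weight $1$. At a
crossing point we find commuting meridians $\mu_B,\mu_L\in G_z$. Put
$$\delta=\mu_B\mu_L^{-1}\in\Phi,\qquad
T(g)=\mu_Lg\mu_L^{-1}\quad(g\in\Phi).$$
Since $G_z=\Phi\rtimes\langle\mu_L\rangle$, the subgroup $R_z$ is
normally generated by $\delta^6$ and the elements $T(g)g^{-1}$.

For $m=2,3$, the component of $\rho^{-1}(U_z)$ through $o_m$ is a disk
which covers $U_z$ with degree $m$. The group over the punctured disk
is $\Phi\rtimes\langle\mu_L^m\rangle$. The two components of the central
fiber have meridians $\mu_L^m$ and $\mu_B^m$, and weights $1$ and
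$6/m$. So $\mu_L^m$ and $\mu_B^6$ die in $\Pi(V')$. It follows that $R$
contains $\delta^6$ and all the elements $T^m(g)g^{-1}$. Using both
values of $m$, we find
$$T(g)\equiv T^2(T(g))=T^3(g)\equiv g\pmod R.$$
Hence $R_z\subset R$.
\end{proof}

We now finish the proof. By Lemmas~\ref{lemma:trivial}
and~\ref{lemma:basechange}, the group $\Pi(V_2)$ is finite. The surface
$M_0$ is smooth and Galois over $V_2$, with ramification indices equal
to the weights, so $\pi_1(M_0)$ is a subgroup of $\Pi(V_2)$. The
universal cover $M$ of $M_0$ is therefore a simply connected smooth
projective surface. By Lemma~\ref{lemma:unfolded} it is an unfolded
cover of $P\times P$, and by Lemma~\ref{lemma:criterion} the map
$h:M\to M$ is expansive.

The preimage of $B_3'$ in $V_1$ consists of $n$ disjoint curves of
square $-1$. They pull back to disjoint divisors of negative square in
$M$. Thus $b_2(M)\geq n$, and $n$ is arbitrarily large.

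The points of $M\setminus p^{-1}(Z)$ lying over pairs of rational
points are periodic, hyperbolic and dense. The map $h$ preserves the
pullback of Lebesgue measure. Each point of $M\setminus p^{-1}(Z)$ has
a neighborhood which is a box in the coordinates $(\re z,\im z)$. By
\eqref{eq:scale}, the two families of plaques in the box are contracted
by forward and by backward iteration respectively. Hopf's argument
shows that the Birkhoff averages of a continuous function are almost
everywhere constant on each box. Since $M\setminus p^{-1}(Z)$ is
connected, $h$ is ergodic. Theorem~\ref{thm:main} is proved.

\s Products of expansive homeomorphisms are expansive, so
Question~\ref{q1} has a positive answer in every dimension divisible by
four. Also, the suspension of $h$ is an expansive flow~\cite{BW} on a
closed $5$-manifold with fundamental group $\Z$. In dimension three, by
contrast, an expansive flow forces the fundamental group to grow
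exponentially~\cite{Pa}.

\s Our map is not smooth along the whole of $p^{-1}(Z)$, and it says
nothing about Anosov diffeomorphisms. Our manifolds have large second
homology, so the following case of Question~\ref{q1} is also untouched.

\begin{q}
Does a sphere of dimension at least $3$ carry an expansive
homeomorphism?
\end{q}

\section{A question}

In~\cite{CHL} the twisting curves are chosen so that the pseudo-Anosov
map acts trivially on homology. Its action on the fundamental group
still keeps it from being isotopic to the identity. On our manifolds
this obstruction is gone, and a homeomorphism which acts trivially on
$H_2(M;\Z)$ is topologically isotopic to the identity~\cite{Qu}. We
have not computed the action of the lifts of $g_1$ and $g_2$ on this
group.

\begin{q}
Is there a simply connected unfolded cover on which some hyperbolic
product of affine twists acts trivially on $H_2(M;\Z)$? More generally,
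can an expansive homeomorphism of a closed manifold be isotopic to the
identity?
\end{q}

\end{document}
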